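\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\renewcommand{\qedsymbol}{$\bullet$}

\newcommand{\ov}{\overline}
\newcommand{\tp}{\widetilde p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}

\title{Rounding the Frank--Jord\'an Theorem:\\
A $3/2$-Approximation for Undirected Node-Connectivity Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The supermodular arc-covering theorem of Frank and Jord\'an gives the least number $\nu_0$ of new arcs that make a digraph $k$-connected. For an undirected graph, with $k$ part of the input, the complexity of finding the least number $\tau$ of new edges is a long-standing open problem, and the directed theorem gives only $\nu_0/2\le\tau\le\nu_0$. We develop a rounding method that finds, in deterministic polynomial time, an augmentation with at most $(\nu_0+\tau)/2\le\frac32\tau$ edges, for every graph and every $k$. The method also shows that only short odd cycles of the complement can keep the directed formula from being nearly exact: if the complement has no odd cycle shorter than $g$, then $\tau\le(1+3/g)\,\nu_0/2$. The order of this error term is best possible.
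\end{abstract}

\section{Introduction}

Frank and Jord\'an \cite{FJ} determined the least number of new arcs that make a digraph $k$-connected. Their min-max theorem on covering pairs of sets has since solved several other problems whose weighted versions are {\bf NP}-hard. B\'erczi and Frank applied it to matroidal term rank augmentation \cite{BF2} and to degree-specified connectivity augmentation of digraphs \cite{BF3}. In these applications the new edges either have a direction or join the two classes of a bipartite graph. The principal problem outside this setting is {\bf undirected node-connectivity augmentation}: given a graph $G$ on $n$ nodes and an integer $k<n$, find the least number $\tau$ of new edges that make $G$ $k$-connected. Whether this is polynomially solvable or {\bf NP}-hard is still listed as open \cite{KT}.

Jackson and Jord\'an \cite{JJ05} solved the problem for each fixed $k$, and V\'egh \cite{Vegh} solved it when $G$ is already $(k-1)$-connected. The case $k=n-3$ is equivalent to finding a largest square-free 2-matching; see \cite{BK}, and \cite{NT} for an approximation scheme for that maximization problem. Following Jord\'an \cite{Jordan}, algorithms with an additive error depending on $k$ were given in \cite{IN,JJ00}. For an arbitrary initial graph this error is quadratic in $k$, so it can be much larger than $\tau$. The best ratio for unrestricted $k$ that we know of in the literature is $2$. It is obtained by replacing each edge of $G$ with two opposite arcs, adding an optimal set of $\nu_0$ arcs, and forgetting the directions. (For recent work on the minimum cost version, see \cite{BN}.)

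In this paper we obtain the ratio $3/2$ with no assumption on $G$ or $k$. The main theorem finds an edge-set $X$ together with a {\em smallest} edge-set $Y$ that completes $G+X$ to a $k$-connected graph, in such a way that $2|X|+|Y|\le\nu_0$. Two approximate min-max theorems follow from the same algorithm. If no set of fewer than $k$ nodes separates $G$ into four or more components, then $\tau\le\frac34\nu_0$. If the complement of $G$ has no odd cycle shorter than $g$, then $\tau\le(1+3/g)\nu_0/2$. We do not settle the exact complexity of the problem.

The basic tool is the Frank--Jord\'an theorem (Theorem \ref{thm:FJ} below). From an optimal dual solution and its reverse we build an auxiliary graph. Every stable set of this graph tells us which arcs can be dropped from a suitable optimal directed solution. Every edge of it either allows progress or leads to an obstruction, and the obstructions combine into a proof that the remaining problem has been solved optimally.

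Several ingredients have predecessors. The uncrossing arguments follow \cite{FJ}, and Lemma \ref{lem:lift} is related to the observation made there that in-degrees and out-degrees can be prescribed independently. Symmetric posets and cross-free families were used by Fleiner \cite{Fl97} and V\'egh \cite{Vegh}. Our critical pairs and cliques correspond to the dangerous sets and shredders of the splitting-off method \cite{Jordan,CT,JJ05}. Singling out the smaller side of a separation is a standard device, used for example in \cite{KN}.

\subsection{Notions and notation}

Throughout, $G=(V,E)$ is a simple graph on $n>k$ nodes and $d:=n-k$. Edge-sets and arc-sets may contain several copies of an element. The signs $+$ and $-$ add and remove copies.

A {\bf pair} $R=(R^-,R^+)$ consists of two disjoint non-empty subsets of $V$, its {\bf tail} and its {\bf head}, with no edge of $G$ between them. Let $\cP$ be the family of all pairs. The {\bf reverse} of $R$ is $\ov R=(R^+,R^-)$, and a bar also denotes the reversal of an arc, an arc-set or a family. An arc $uv$ {\bf covers} $R$ if $u\in R^-$ and $v\in R^+$. An edge covers $R$ if one of its orientations does. For an arc-set or edge-set $D$, let $\delta_D(R)$ be the number of its elements covering $R$.

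Two pairs are {\bf dependent} if some arc covers both, that is, if their tails meet and their heads meet. Otherwise they are {\bf independent}. A family is independent if any two of its members are. We write $R\le T$ if $R^-\subseteq T^-$ and $R^+\supseteq T^+$. Reversal turns this order around, and the members of a chain are covered by a common arc. Note that $R$ and $\ov R$ are independent, and that no pair $P$ satisfies both $P\le R$ and $P\le\ov R$. Two dependent, incomparable pairs {\bf cross}. For dependent $R$ and $T$, the {\bf meet} and the {\bf join}
\[
R\wedge T=(R^-\cap T^-,\ R^+\cup T^+),\qquad R\vee T=(R^-\cup T^-,\ R^+\cap T^+)
\]
are pairs, and every arc $a$ satisfies
\begin{equation}\label{eq:sub}
\delta_a(R)+\delta_a(T)\ge\delta_a(R\wedge T)+\delta_a(R\vee T).
\end{equation}
A family $\cF$ is {\bf crossing} if it contains the meet and the join of any two dependent members, and {\bf symmetric} if $\ov\cF=\cF$.

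Let $p_0(R):=|R^-|+|R^+|-d$. A {\bf demand function} is a function $p_X:=p_0-\delta_X$, where $X$ is an edge-set. Every demand function $p$ satisfies $p(\ov R)=p(R)$ and
\begin{equation}\label{eq:super}
p(R)+p(T)\le p(R\wedge T)+p(R\vee T)\quad\text{for dependent $R$ and $T$.}
\end{equation}
For a family $\cL$, we write $\tp(\cL)=\sum_{R\in\cL}p(R)$. An arc-set $D$ is a {\bf cover} of $p$ on $\cF$ if $\delta_D(R)\ge p(R)$ for each $R\in\cF$. An edge-set with this property is an {\bf edge-cover}. A pair with $\delta_D(R)=p(R)$ is {\bf tight} for $D$. When $\cF$ is not mentioned, it is $\cP$.

\begin{theorem}[Frank and Jord\'an \cite{FJ}]\label{thm:FJ}
Let $\cF$ be a crossing family and $p$ an integer-valued function on $\cF$ satisfying \eqref{eq:super}. The least size $\nu(\cF,p)$ of a cover of $p$ on $\cF$ equals the largest value of $\tp(\cL)$ over independent families $\cL\subseteq\cF$. Suppose that $\sum_a x_a\delta_a-p$ can be minimized over $\cF$ in polynomial time for every non-negative rational weighting $x$ of the arcs. Then a cover and a family attaining the optimum can be found in polynomial time.
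\end{theorem}

For the computation of the family, see also \cite{Fl01}. We write $\nu(p)=\nu(\cP,p)$ and $\nu_0=\nu(p_0)$. A cover attaining the minimum is {\bf optimal}. An independent family is optimal if it attains the maximum and $p$ is positive on each of its members. The following consequence is used throughout: each member of an optimal family is tight for each optimal cover, and each arc of an optimal cover covers exactly one member of the family.

\section{Symmetric covering and rounding}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial algorithm that finds edge-sets $X$ and $Y$ such that $Y$ is a smallest edge-cover of $p_X$ and
\[
2|X|+|Y|\le\nu_0 .
\]
\end{theorem}

It may help to keep the case $k=n-2$ in mind. There the problem is a maximum matching problem in the complement of $G$, the directed problem is its fractional relaxation, and the frames defined below play the role of optimal half-integral dual solutions.

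\subsection{Tight pairs and frames}

In this subsection $p=p_X$ is a fixed demand function and $\nu=\nu(p)$.

Let $\cK$ be an independent family. A pair $R$ is {\bf above} $\cK$ if $K\le R$ for every $K\in\cK$ dependent with $R$. It is {\bf below} $\cK$ if $R\le K$ for every such $K$. A pair crossing no member of $\cK$ is above or below $\cK$, since $K'<R<K$ would make $K'$ and $K$ dependent.

\begin{lemma}\label{lem:reduce}
Let $\cF$ be a crossing family, and let $\cK\subseteq\cF$ be an independent family whose members are tight for an arc-set $D$. If $\delta_D(R)\ge p(R)$ for each $R\in\cF$ that is above or below $\cK$, then $D$ covers $p$ on $\cF$.
\end{lemma}

\begin{proof}
We use induction on the number of members of $\cK$ crossed by $R\in\cF$. Suppose that $R$ crosses $K\in\cK$. Neither $R\wedge K$ nor $R\vee K$ crosses $K$. Consider a member $K'$ not crossed by $R$. If $K'$ is independent of $R$, then it is independent of the meet and the join by \eqref{eq:sub}. If $K'\le R$, then the heads of $K'$ and $K$ meet, so their tails are disjoint. Hence $K'$ is independent of $R\wedge K$, while $K'\le R\vee K$. The case $K'\ge R$ is analogous. Thus the induction hypothesis applies to the meet and the join, and
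\[
\delta_D(R)\ge\delta_D(R\wedge K)+\delta_D(R\vee K)-\delta_D(K)\ge p(R\wedge K)+p(R\vee K)-p(K)\ge p(R).\qedhere
\]
\end{proof}

Let $h(R):=|R^-|-|R^+|$, and fix an ordering of $V$. We call $R$ {\bf low} if $h(R)<0$, or if $h(R)=0$ and the first node of $R^-\cup R^+$ lies in $R^-$. Otherwise $R$ is {\bf high}. Exactly one of $R$ and $\ov R$ is low. Since $R<T$ implies $h(R)<h(T)$, if $T$ is low then so is every $R\le T$.

\begin{lemma}\label{lem:low}
Let $D$ be a cover of $p$, and let $R$ and $T$ be low tight pairs with $p(R),p(T)>0$. If their heads are disjoint and $z\in R^-\cap T^-$, then every arc of $D$ covering $R$ or $T$ has tail $z$.
\end{lemma}

\begin{proof}
Add to $D$ both orientations of each edge of $X$. The resulting arc-set $C$ covers $p_0$, with equality on $R$ and $T$. Let $r$ and $t$ be the numbers of arcs of $C$ from $z$ to $R^+$ and to $T^+$. The pair $(\{z\},R^+\cup T^+)$ shows that
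\begin{equation}\label{eq:star}
r+t\ge1+|R^+|+|T^+|-d.
\end{equation}
If $|R^-|\ge2$, then the pair $(R^--z,R^+)$ shows that $r\le1$. The same holds for $T$.

If both tails are $\{z\}$, there is nothing to prove. If $R^-=\{z\}$ and $|T^-|\ge2$, then $r=1+|R^+|-d$, and \eqref{eq:star} gives $t\ge|T^+|\ge|T^-|\ge2$, which is impossible. By symmetry we may therefore assume that both tails have at least two nodes. As the pairs are low, $2|R^+|\ge d+p_0(R)$ and $2|T^+|\ge d+p_0(T)$. Hence
\[
2\ge r+t\ge1+\tfrac12\bigl(p_0(R)+p_0(T)\bigr)\ge2 .
\]
It follows that $r=\delta_C(R)=1$ and $t=\delta_C(T)=1$.
\end{proof}

An optimal family $\cJ$ for $p$ is a {\bf frame} if
\begin{equation}\label{eq:frame}
P\le\ov Q\quad\text{whenever $P,Q\in\cJ$ and the pairs $P$, $\ov Q$ are dependent.}
\end{equation}

\begin{lemma}\label{lem:frame}
Let $\cF$ be a symmetric crossing family, and let $\cL\subseteq\cF$ be an optimal family for $p$, so that $\tp(\cL)=\nu$. In polynomial time one can find a frame $\cJ\subseteq\cF$ such that no arc covers more members of $\cJ+\ov\cJ$ than of $\cL+\ov\cL$.
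\end{lemma}

\begin{proof}
Start with $\cL+\ov\cL$, counted with multiplicities. While two members $R$ and $T$ cross, replace them by their meet and join, do the same with $\ov R$ and $\ov T$, and discard the members with $p\le0$. The number of members is at most $2\nu$ and never grows. A replacement in which nothing is discarded increases the sum of the values $h^2$. So the procedure ends in polynomial time.

The final family is symmetric and has no crossing members. Its total value is at least $2\nu$, and each arc covers at most two of its members. In particular, no three members form a chain. Let $D$ be an optimal cover. As $|D|=\nu$, every member is tight and every arc of $D$ covers exactly two members. These two are comparable, and the smaller one is a minimal member. Hence the set $\cJ$ of minimal members is independent and has value $\nu$. If $P,Q\in\cJ$ and $P,\ov Q$ are dependent, then they are comparable, and $P\le\ov Q$ by the minimality of $P$.
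\end{proof}

Now fix a frame $\cJ$. Its {\bf middle family} $\cM$ consists of the pairs $R$ for which both $R$ and $\ov R$ are above $\cJ$. It is symmetric, and it contains $\cJ$ by \eqref{eq:frame}. For a pair $R$ above $\cJ$, let
\[
S(R):=\{P\in\cJ:P\le R\},\qquad\sigma(R):=\tp(S(R))-p(R).
\]

\begin{lemma}\label{lem:middle}
The pairs above $\cJ$ form a crossing family, and hence so does $\cM$. For dependent $R,T\in\cM$ we have $S(R\wedge T)=S(R)\cap S(T)$, $S(R\vee T)=S(R)\cup S(T)$, and
\begin{equation}\label{eq:sigma}
\sigma(R\wedge T)+\sigma(R\vee T)\le\sigma(R)+\sigma(T).
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ and $T$ be dependent pairs above $\cJ$. If $P\in\cJ$ is dependent with their meet or join, then by \eqref{eq:sub} it is dependent with one of them, say with $R$. Thus $P\le R\le R\vee T$. If $P$ is dependent with the meet, then $P^-$ meets $T^-$, and $P^+\supseteq R^+$ meets $T^+$. So $P\le T$ as well, and $P\le R\wedge T$. This proves all statements but \eqref{eq:sigma}, which now follows from \eqref{eq:super}.
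\end{proof}

We shall apply the algorithm of Theorem \ref{thm:FJ} on $\cP$ and on $\cM$, to functions of the form $p_0-\delta_C$ with $C$ an arc-set. To see that this is possible, fix an arc $uv$ and encode a pair $R$ covered by $uv$ with the $(0,1)$-variables $\alpha_x=[x\in R^-]$ and $\beta_x=[x\notin R^+]$. Thus $\alpha_u=1$, $\beta_v=0$, and $\alpha_x\le\beta_y$ whenever $x=y$ or $xy\in E$. For $R$ to be above $\cJ$, each $P\in\cJ$ imposes the following conditions. If $v\in P^+$, we need $\alpha_x\le\alpha_{x'}$ and $\alpha_x\le\beta_y$ for $x,x'\in P^-$ and $y\notin P^+$. If $v\notin P^+$, we need $\alpha_x\le\beta_y$ for $x\in P^-$ and $y\in P^+$. The conditions for $\ov R$ are likewise inequalities between two variables. Since $\delta_{xy}(R)=\alpha_x(1-\beta_y)$ and $p_0$ is affine in the variables, the required minimization takes one minimum cut computation for each $uv$.

Define a graph $\Gamma$ on the node-set $\cJ$ by making $P$ and $Q$ {\bf adjacent} if $P\le\ov Q$. This relation is symmetric, and adjacent members have disjoint tails. The high members form a stable set, since $P\le\ov Q$ with $Q$ high implies that $P$ is low.

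As $\cJ\subseteq\cM$, we have $\nu(\cM,p)=\nu$. Let $C$ be an optimal cover of $p$ on $\cM$. Each arc of $C$ covers exactly one $P\in\cJ$ and exactly one $\ov Q\in\ov\cJ$. We call $P$ its {\bf source}, $Q$ its {\bf target}, and $(P,Q)$ its {\bf type}. The source and the target are adjacent. Each $P\in\cJ$ is the source of $p(P)$ arcs and the target of $p(P)$ arcs. By the definition of $\cM$,
\begin{equation}\label{eq:type}
\text{an arc of type $(P,Q)$ covers $R\in\cM$ if and only if $P\le R\le\ov Q$.}
\end{equation}
An arc is {\bf lost at} $R\in\cM$ if its source is in $S(R)$ but it does not cover $R$. The number of such arcs in $C$ is $\tp(S(R))-\delta_C(R)$. Therefore
\begin{equation}\label{eq:lost}
\text{at most $\sigma(R)$ arcs of $C$ are lost at $R$, with equality if and only if $R$ is tight.}
\end{equation}
In particular, $\sigma\ge0$ on $\cM$.

Fix an optimal cover $D_0$ of $p$. The tails of its $p(P)$ arcs with source $P$ form a multiset, whose elements are the {\bf ports} of $P$. An optimal cover $D$ of $p$ is {\bf balanced} if, for each $P\in\cJ$, both the tails of the arcs with source $P$ and the heads of the arcs with target $P$ are exactly the ports of $P$. If $D$ is balanced, so is $\ov D$.

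\begin{lemma}\label{lem:lift}
Let $C$ be an optimal cover of $p$ on $\cM$. For each $P\in\cJ$, assign the ports of $P$ bijectively as new tails to the arcs with source $P$, and bijectively as new heads to the arcs with target $P$. For any choice of these bijections, the resulting arc-set $D$ is a balanced cover of $p$, and every arc keeps its type.
\end{lemma}

\begin{proof}
If $P$ and $Q$ are adjacent, every arc from $P^-$ to $Q^-$ has type $(P,Q)$. So the types are unchanged, the members of $\cJ$ and $\ov\cJ$ are tight for $D$, and $D$ covers $p$ on $\cM$ by \eqref{eq:type}.

Let $R$ be below $\cJ$. An arc with source $P$ covers $R$ if and only if $R\le P$ and the tail of the arc is in $R^-$. Hence $\delta_D(R)=\delta_{\ov D}(R)=\delta_{D_0}(R)\ge p(R)$. Thus $D$ meets the demand of every pair below $\cJ$ and, by reversal, of every pair above $\ov\cJ$.

Apply Lemma \ref{lem:reduce} to the family of pairs above $\cJ$, with $\cK=\ov\cJ$. The members of this family below $\ov\cJ$ form $\cM$, so $D$ meets the demand of every pair above $\cJ$. A second application, to $\cP$ with $\cK=\cJ$, finishes the proof.
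\end{proof}

The next lemma turns arcs into edges.

\begin{lemma}\label{lem:stable}
Let $D$ be a balanced cover and $\cU$ a stable set of $\Gamma$. Delete from $D$ the arcs with source in $\cU$, and forget the directions of the others. The resulting $\nu-\tp(\cU)$ edges form an edge-cover of $p$.
\end{lemma}

\begin{proof}
Let $D'$ be the set of remaining arcs. We must show that $C:=D'+\ov{D'}$ covers $p$. By \eqref{eq:frame} and the stability of $\cU$, the family $\cK:=\cU\cup\ov\cU$ is independent. For $Q\in\cU$, all arcs of $D$ with target $Q$ belong to $D'$. Their reverses are the only arcs of $C$ covering $Q$, and the tails of these reverses are the ports of $Q$. In particular, $Q$ and $\ov Q$ are tight for $C$.

Let $R$ be below $\cK$. An arc covering $Q\in\cU$ covers $R$ if and only if $R\le Q$ and its tail is in $R^-$. So the reversed arcs just described cover $R$ as many times as the deleted arcs do, and $\delta_C(R)\ge\delta_D(R)\ge p(R)$. If $R$ is above $\cK$, then $\ov R$ is below $\cK$, and $\delta_C(R)=\delta_C(\ov R)\ge p(R)$. Now Lemma \ref{lem:reduce} applies.
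\end{proof}

\subsection{Proof of the main theorem}

The algorithm maintains an edge-set $X$ and a frame $\cJ$ for $p=p_X$. The symbols $\nu$, $\cM$, $S$, $\sigma$ and $\Gamma$ refer to the current $p$ and $\cJ$. Let $\lambda=\lambda(\cJ)$ be the total demand of the low members of $\cJ$, and let $\Gamma_0$ be the subgraph of $\Gamma$ induced by them. We start with $X=\emptyset$ and a frame given by Lemma \ref{lem:frame}. There are two kinds of {\bf steps}.

A {\bf raising} replaces $\cJ$ by a different frame $\cL\subseteq\cM$. Each arc of an optimal cover covers one $P\in\cJ$ and one $R\in\cL$. Here $P\le R$, and $P<R$ for at least one arc. Summing over the arcs, we see that $\lambda$ does not increase, while $\sum_{P\in\cJ}p(P)h(P)$ strictly increases. So at most $2n\nu$ raisings can follow one another.

An {\bf extension} adds an edge to $X$ and chooses a frame for the new demand function, in such a way that $\nu$ decreases by at least $1$ and $\lambda$ decreases by at least $2$.

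Consequently, at all times
\begin{equation}\label{eq:inv}
2|X|+\lambda\le\nu_0\qquad\text{and}\qquad|X|+\nu\le\nu_0 .
\end{equation}
As $\nu_0\le n^2$, the number of steps is polynomial. We first describe how to look for a step. Then we show that, if none is found, a smallest edge-cover of $p$ is at hand.

\subsubsection*{Looking for a step}

For $R\in\cM$, let $\cJ_R:=\cJ-S(R)+R$. By the definition of $\cM$, this family is independent and satisfies \eqref{eq:frame}. Its value is $\nu-\sigma(R)$. This proves our first claim.

\begin{claim}\label{cl:zero}
If $R\in\cM-\cJ$, $p(R)>0$ and $\sigma(R)=0$, then replacing $\cJ$ by $\cJ_R$ is a raising.
\end{claim}

We say that $R\in\cM$ {\bf spans} an edge $PQ$ of $\Gamma_0$ if $P,Q\in S(R)$. It is {\bf critical} if it spans an edge of $\Gamma_0$ and $\sigma(R)=1$.

\begin{claim}\label{cl:edge}
Given an edge $PQ$ of $\Gamma_0$, in polynomial time we can either make a step, or find both a balanced cover containing an arc of type $(P,Q)$ and a low critical pair spanning $PQ$.
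\end{claim}

\begin{proof}
Choose ports $u$ of $P$ and $v$ of $Q$, and let $a$ be the arc $uv$.

Suppose that $\nu(\cM,p-\delta_a)=\nu$. Then Theorem \ref{thm:FJ} gives an optimal family for $p$ inside $\cM$ none of whose members is covered by $a$. Lemma \ref{lem:frame} turns it into a frame $\cL\subseteq\cM$ such that $a$ covers at most one member of $\cL+\ov\cL$. Since $a$ covers two members of $\cJ+\ov\cJ$, we have found a raising.

Otherwise $a$ belongs to an optimal cover of $p$ on $\cM$ and hence, by Lemma \ref{lem:lift}, to a balanced cover $D$. Let $p':=p-\delta_a-\delta_{\ov a}$ be the demand function of $X+uv$. Then $\nu(\cM,p')$ is $\nu-2$ or $\nu-1$.

\medskip\noindent{\bf Case 1} \ $\nu(\cM,p')=\nu-2$.
Some optimal cover of $p$ on $\cM$ contains both $a$ and $\ov a$, and the ports in Lemma \ref{lem:lift} can be assigned so as to keep both arcs. Hence $\nu(p')=\nu-2$, and the members of $\cJ$ with $p'>0$ form a frame for $p'$. As $P$ and $Q$ are low, $\lambda$ decreases by $2$. This is an extension.

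\medskip\noindent{\bf Case 2} \ $\nu(\cM,p')=\nu-1$.
The arc-sets $D_1:=D-a$ and $D_2:=\ov D-\ov a$ cover $p'$. So they are optimal covers, and $\nu(p')=\nu-1$. By Theorem \ref{thm:FJ} and Lemma \ref{lem:frame}, we find a frame $\cL\subseteq\cM$ for $p'$. Sources still refer to $\cJ$. Call an arc {\bf low} if its source is low. Each of $D_1$ and $D_2$ has $\lambda-1$ low arcs, and by \eqref{eq:type} only low arcs can cover a low member of $\cL$. Hence
\[
\Delta:=\lambda-1-\lambda(\cL)\ge0,
\]
where $\lambda(\cL)$ is computed with $p'$. In each of $D_1$ and $D_2$, exactly $\Delta$ low arcs cover high members of $\cL$. If $\Delta\ge1$, then adding $uv$ and passing to $\cL$ is an extension. So assume that $\Delta=0$. In both covers, the low arcs are then exactly those covering low members of $\cL$.

Let $m(x)$ be the number of occurrences of a node $x$ among the ports of the low members of $\cJ$. The number of low arcs with tail $x$ is $m(x)-[x=u]$ in $D_1$ and $m(x)-[x=v]$ in $D_2$. There is an arc in $D_1$ with source $Q$ and tail $v$. It covers a low member $R\in\cL$, and $Q\le R$.

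We show that $R^-$ is disjoint from the tails of the other low members of $\cL$. Two members of $\cL$ with intersecting tails have disjoint heads. So if $R^-$ shared a node $z$ with such a tail, Lemma \ref{lem:low} would give $z=v$. The same lemma would then show that, in both $D_1$ and $D_2$, the low arcs with tail $v$ are exactly the arcs covering those low members of $\cL$ whose tail contains $v$. These members are tight for both covers, so $m(v)=m(v)-1$, a contradiction.

Therefore, in both covers, the arcs covering $R$ are exactly the low arcs with tail in $R^-$. Their number is the same in $D_1$ and $D_2$, and $v\in R^-$. It follows that $u\in R^-$. An arc of $D_2$ with source $P$ and tail $u$ thus covers $R$, so $P\le R$. Finally, neither $a$ nor $\ov a$ covers $R$. Hence $\delta_D(R)=p(R)$, and $a$ is the only arc of $D$ lost at $R$. By \eqref{eq:lost}, $\sigma(R)=1$.
\end{proof}

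We apply Claim \ref{cl:edge} to every edge of $\Gamma_0$, and assume from now on that it gives no step. Since the reverse of a balanced cover is balanced, both types belonging to each edge of $\Gamma_0$ occur in balanced covers. An arc of type $(P,Q)$ is lost at every pair spanning $PQ$, as $Q\le R\le\ov Q$ is impossible. So every pair spanning an edge of $\Gamma_0$ has $\sigma\ge1$.

\begin{claim}\label{cl:high}
Given a high critical pair $R$, we can make an extension.
\end{claim}

\begin{proof}
Let $R$ span $PQ$, and let $D$ be a balanced cover containing an arc $a=uv$ of type $(P,Q)$. Add the edge $uv$ to $X$. It covers no member of $\cJ_R$, so this family still has value $\nu-1$, and $p(R)=\tp(S(R))-1>0$. The $\nu-1$ arcs of $D-a$ cover the new demand function, so $\cJ_R$ is a frame for it. We have removed at least two low members and added none.
\end{proof}

Let $\cR$ be the set of low critical pairs found in Claim \ref{cl:edge}. Suppose that two distinct dependent members of $\cR$ have a join with $\sigma\le1$. This join is critical. If it is high, we make an extension. If it is low, we replace the two members by it and repeat. Unless a step is made, we arrive at a set $\cR$ of low critical pairs spanning every edge of $\Gamma_0$ for which, by \eqref{eq:sigma},
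\begin{equation}\label{eq:meet}
\sigma(R\wedge T)=0\quad\text{for any two distinct dependent $R,T\in\cR$.}
\end{equation}
Lastly, we try Claim \ref{cl:zero} on all meets $R\wedge T$ and $R\wedge\ov T$ that are defined for $R,T\in\cR$. If this also fails, the search stops. In this {\bf final state},
\begin{equation}\label{eq:final}
\text{each of these meets with $p>0$ and $\sigma=0$ belongs to $\cJ$.}
\end{equation}

\subsubsection*{The final state}

\begin{claim}\label{cl:unique}
Each edge $PQ$ of $\Gamma_0$ is spanned by exactly one member of $\cR$. If $R\in\cR$, $P\in S(R)$ and $Q\notin S(R)$, then $R\le\ov Q$.
\end{claim}

\begin{proof}
Let $D$ be a balanced cover containing an arc $a$ of type $(P,Q)$. This arc is lost at every member spanning $PQ$. By \eqref{eq:type}, it suffices to show that it is not lost at two distinct members $R,T\in\cR$.

Suppose that it is. By \eqref{eq:lost}, $R$ and $T$ are tight and no other arc is lost at them. Take $z\in P^-$, so $z\in R^-\cap T^-$. The set $S(R)$ contains two adjacent members, and the tail of one of them avoids $z$. An arc of $D$ with this member as its source differs from $a$, so it covers $R$, and its tail is not $z$. By Lemma \ref{lem:low}, the heads of $R$ and $T$ meet. Thus $R$ and $T$ are dependent. By \eqref{eq:sub}, $a$ is lost at $R\wedge T$, contradicting \eqref{eq:meet}.
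\end{proof}

For $R\in\cR$, all members of $S(R)$ are low. We call $R$ {\bf closed} if $S(R)$ is a union of components of $\Gamma_0$. A component of $\Gamma_0$ is a {\bf clique} if it has an edge and none of its edges is spanned by a closed member of $\cR$. The next claim justifies this name.

\begin{claim}\label{cl:clique}
A clique is a complete graph on $c\ge3$ members $P_1,\dots,P_c$, each of demand $1$. The member $R_{ij}\in\cR$ spanning $P_iP_j$ has $S(R_{ij})=\{P_i,P_j\}$, and for distinct $i,j,l$,
\begin{equation}\label{eq:clique}
R_{ij}\le\ov{P_l}\qquad\text{and}\qquad R_{ij}\wedge\ov{R_{il}}=P_j .
\end{equation}
\end{claim}

\begin{proof}
Let $PQ$ be an edge of the clique, spanned by $R\in\cR$. As $R$ is not closed, some low member outside $S(R)$ has a neighbour in $S(R)$. Let $L$ be any such member. By Claim \ref{cl:unique}, $R\le\ov L$, so $L$ is adjacent to every member of $S(R)$. Let $T\in\cR$ span $PL$. Since $T\ne R$, we have $Q\notin S(T)$ and hence $T\le\ov Q$. Now both $R$ and $\ov T$ lie between $Q$ and $\ov L$, so they are dependent.

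Let $N:=R\wedge\ov T$ and $N':=T\wedge\ov R$. The latter is the reverse of $R\vee\ov T$. We have $S(N)\subseteq S(R)-S(T)$ and $S(N')\subseteq S(T)-S(R)$. By \eqref{eq:super} and $\sigma\ge0$,
\[
\tp(S(R))+\tp(S(T))-2\le p(N)+p(N')\le\tp(S(R))+\tp(S(T))-2\,\tp\bigl(S(R)\cap S(T)\bigr).
\]
Since $P\in S(R)\cap S(T)$, equality holds throughout. Thus $p(P)=1$, $S(N)=S(R)-P$ and $\sigma(N)=0$. As $Q\in S(N)$, we get $p(N)>0$, and \eqref{eq:final} gives $N=Q$. Therefore $S(R)=\{P,Q\}$.

We have shown that the ends of each edge of the clique have a further neighbour in $\Gamma_0$, and that every such neighbour is adjacent to both ends. So the component is complete and $c\ge3$. The relations $R\le\ov L$ and $N=Q$ give \eqref{eq:clique}.
\end{proof}

A clique is {\bf isolated} if none of its members has a high neighbour in $\Gamma$. Let $\kappa$ be the number of isolated cliques, and let $F$ be an arbitrary edge-cover of $p$.

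\begin{claim}\label{cl:tree}
For a clique with $c$ members, at least $c-1$ edges of $F$ cover some member of it. If the clique is not isolated, at least $c$ edges do.
\end{claim}

\begin{proof}
An edge covers at most two members of $\cJ$. This settles the case of an isolated clique with $c=3$, which we now exclude.

Suppose that a high member $Q$ is adjacent to $P_j$, and let $i,j,l$ be distinct. By \eqref{eq:clique}, $Q^-\subseteq P_j^+=R_{ij}^+\cup R_{il}^-$. The heads of $Q$ and $R_{il}$ both contain $P_j^-$. If their tails met, we would have $Q\le R_{il}$, although $R_{il}$ is low. So $Q^-\subseteq R_{ij}^+$. Then $R_{ij}$ and $\ov Q$ are dependent, and hence $R_{ij}\le\ov Q$. In particular, $Q$ is adjacent to $P_i$. Repeating the argument, we find that $R_{ij}\le\ov Q$ for all $i\ne j$.

In either case $R_{ij}$ and $R_{il}$ are dependent, since their heads contain $Q^-$ or the tail of a fourth member of the clique. By \eqref{eq:meet} and \eqref{eq:final}, their meet is $P_i$. Applying this with $l$ as the common index, we get $R_{ij}^-\subseteq P_l^+=R_{il}^+\cup R_{jl}^+$. By \eqref{eq:clique}, $R_{ij}^-\cap R_{il}^+=P_j^-$ and $R_{ij}^-\cap R_{jl}^+=P_i^-$. Therefore $R_{ij}^-=P_i^-\cup P_j^-$.

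Let $I$ be a non-empty subset of $\{1,\dots,c\}$, required to be proper if the clique is isolated. Fix $i\in I$. Starting from $P_i$, take joins with the pairs $R_{ij}$ $(j\in I-i)$, one at a time. These joins exist, since all the heads contain $Q^-$, or all contain $P_l^-$ for some $l\notin I$. At each stage $p(R_{ij})=1$, while the meet has $S=\{P_i\}$ and so has demand at most $1$. By \eqref{eq:super}, the resulting pair $R_I$ satisfies
\begin{equation}\label{eq:RI}
p(R_I)\ge1,\qquad R_I^-=\bigcup_{j\in I}P_j^-,\qquad P_j\le R_I\quad(j\in I).
\end{equation}
An edge of $F$ covering $R_I$ therefore covers a member of the clique and leaves $\bigcup_{j\in I}P_j^-$.

Take the edges of $F$ that cover members of the clique. Shrink each $P_j^-$ to a node $j$, and let a node $0$ represent the rest of $V$. In the resulting graph an edge leaves each set $I$ considered above. So the nodes $1,\dots,c$ lie in one component, and this component also contains $0$ if the clique is not isolated.
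\end{proof}

\begin{claim}\label{cl:bound}
$|F|\ge\lambda-\kappa$.
\end{claim}

\begin{proof}
Let $\cN$ be the set of low members of $\cJ$ outside the cliques. Let $F_2$ consist of the edges of $F$ covering two members of $\cN$. Such an edge covers its two members in opposite directions, so they are adjacent, and the edge of $\Gamma_0$ between them is spanned by a closed member of $\cR$. Let $\cR_F$ be the set of closed members obtained in this way. Then $|\cR_F|\le|F_2|$. By Claim \ref{cl:unique} and the definition of a clique, $S(R)\subseteq\cN$ for each $R\in\cR_F$.

Starting from $\cR_F$, replace two dependent pairs by their join for as long as possible. This preserves the union of the sets $S$, and each of these sets remains a union of components of $\Gamma_0$. By \eqref{eq:sigma} and $\sigma\ge0$, the sum of the values $\sigma$ stays at most $|F_2|$. At the end, discard the pairs with $p\le0$, and call the remaining ones {\bf blocks}. Let $\cQ$ consist of the blocks and of those members of $\cN$ that lie in no $S(R)$ with $R\in\cR_F$. Then
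\[
\tp(\cQ)\ge\tp(\cN)-|F_2|,
\]
and the family $\cQ^*$ formed by $\cQ$ and the members of the cliques is independent.

Let $B$ be a block. We show that $\ov B$ is independent of all low members of $\cJ$ and of all blocks. If a low member $P$ were dependent with $\ov B$, then $P\le\ov B$, so $P$ would be adjacent to each member of the non-empty set $S(B)$. As $S(B)$ is a union of components of $\Gamma_0$, we would also have $P\le B$, which is impossible. Thus $S(\ov B)$ has no low members. If a block $B'$ were dependent with $\ov B$, it would follow that $S(B'\wedge\ov B)=S(B\wedge\ov{B'})=\emptyset$. This gives the contradiction
\[
0<p(B)+p(B')\le p(B'\wedge\ov B)+p(B\wedge\ov{B'})\le0 .
\]

Consequently, an edge of $F_2$ covers no block, and hence no member of $\cQ^*$. If an edge of $F$ covers two members of $\cQ^*$, it covers them in opposite directions, so neither is a block. They are then adjacent members of $\Gamma_0$. Since the edge is not in $F_2$, they belong to the same clique. So we may add up the edges of $F_2$, the edges needed for the individual members of $\cQ$, and the edges counted in Claim \ref{cl:tree}:
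\[
|F|\ge|F_2|+\tp(\cQ)+\bigl(\lambda-\tp(\cN)-\kappa\bigr)\ge\lambda-\kappa.\qedhere
\]
\end{proof}

Let $\cU$ consist of all high members of $\cJ$ and one member of each isolated clique. This is a stable set of $\Gamma$ with $\tp(\cU)=\nu-\lambda+\kappa$. Lemmas \ref{lem:lift} and \ref{lem:stable} give an edge-cover $Y$ of $p$ with
\[
|Y|=\lambda-\kappa .
\]
By Claim \ref{cl:bound} it is a smallest one, and $2|X|+|Y|\le\nu_0$ by \eqref{eq:inv}. This proves Theorem \ref{thm:main}. \hfill$\bullet\ \bullet$

\section{Undirected node-connectivity augmentation}

The link between covering and augmentation is the following well-known fact. We include its short proof.

\begin{lemma}\label{lem:menger}
An edge-set $F$ is an edge-cover of $p_0$ if and only if $G+F$ is $k$-connected.
\end{lemma}

\begin{proof}
Since $p_0(R)=k-|V-(R^-\cup R^+)|$, the graph $G+F$ fails to be $k$-connected exactly when some pair has $\delta_F(R)=0<p_0(R)$. Suppose that $0<\delta_F(R)<p_0(R)$. Then $|R^-|+|R^+|\ge3$, so we can delete from $R$ an end of a covering edge and still have a pair. This decreases $p_0$ by one and $\delta_F$ by at least one. Repeating the deletion, we reach a pair with $\delta_F=0<p_0$.
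\end{proof}

In the same way, $\nu_0$ is the least number of arcs that make the bidirected version of $G$ $k$-connected. Taking both orientations of an optimal undirected augmentation shows that $\nu_0\le2\tau$.

\begin{theorem}\label{thm:approx}
There is a deterministic polynomial algorithm that, given a graph $G$ and an integer $k<n$, makes $G$ $k$-connected by adding at most
\[
\frac{\nu_0+\tau}2\le\frac32\,\tau
\]
edges.
\end{theorem}

\begin{proof}
Take $X$ and $Y$ from Theorem \ref{thm:main}. Then $X+Y$ is an edge-cover of $p_0$, so $G+X+Y$ is $k$-connected, and it remains so when repeated edges are removed. An optimal augmentation covers $p_0$ and hence $p_X$, so $|Y|\le\tau$. Therefore $2(|X|+|Y|)\le\nu_0+|Y|\le\nu_0+\tau$.
\end{proof}

\subsection{Variations}

The term $\tau$ in the bound $(\nu_0+\tau)/2$ cannot be replaced by $\nu_0/2$. For the edgeless graph and $k=1$, we have $\tau=n-1$ and $\nu_0=n$. We now give two conditions under which the directed optimum alone is a good estimate.

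\subsubsection{Separators with few components}

\begin{theorem}\label{thm:shred}
Suppose that the deletion of fewer than $k$ nodes from $G$ never leaves four or more components. Then $\frac12\nu_0\le\tau\le\frac34\nu_0$, and the algorithm adds at most $\frac34\nu_0$ edges.
\end{theorem}

\begin{proof}
In the final state every clique is an isolated triangle. Indeed, any other clique has a pair $R_I$ as in \eqref{eq:RI} with $|I|=3$, and deleting the fewer than $k$ nodes outside $R_I^-\cup R_I^+$ leaves at least four components.

Let $r$ be the number of arcs of a balanced cover whose source and target are both low. Then $\nu\ge2\lambda-r$. Each triangle accounts for three of these arcs. Any other component of $\Gamma_0$ with an edge has total demand at least $2$ and lies in $S(R)$ for a critical pair $R$. By \eqref{eq:lost}, it accounts for at most one arc. Hence $r\le3\kappa+(\lambda-3\kappa)/2$, and $\nu\ge\frac32(\lambda-\kappa)=\frac32|Y|$. By \eqref{eq:inv}, $2|X|+3|Y|\le2\nu_0$. Adding $2|X|+|Y|\le\nu_0$ gives the result.
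\end{proof}

\subsubsection{Complements without short odd cycles}

If the complement $H$ of $G$ is bipartite, the problem is essentially a directed one and $\tau=\nu_0/2$. The next theorem shows that this equality remains approximately true if $H$ has no short odd cycles.

\begin{theorem}\label{thm:girth}
Let $g\ge5$, and suppose that the complement $H$ of $G$ has no odd cycle shorter than $g$. Then
\[
\frac{\nu_0}2\le\tau\le\Bigl(1+\min\Bigl\{\frac13,\frac3g\Bigr\}\Bigr)\frac{\nu_0}2,
\]
and the edge-set found by the algorithm satisfies this upper bound.
\end{theorem}

\begin{proof}
No pair spans an edge of $\Gamma_0$, since a node of its head and a node from each of the two tails would form a triangle of $H$. So every extension comes from Claim \ref{cl:edge}, and $\Gamma_0$ has no edges in the final state.

\begin{claim}\label{cl:walk}
An extension made in Case 2 of Claim \ref{cl:edge} has $6\Delta+3\ge g$.
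\end{claim}

\begin{proof}
We use the notation of that case. Form a digraph on the disjoint union of $\cJ$ and $\cL$. For each arc of $D_1$, draw an arc from its source to the member of $\cL$ that it covers. For each arc of $D_2$, draw an arc from the member of $\cL$ that it covers to its source. Out-degree minus in-degree is $1$ at $Q$, $-1$ at $P$, and $0$ elsewhere. So there is a directed path
\[
Q=P_0,\ R_1,\ P_1,\ \dots,\ R_s,\ P_s=P\qquad(P_i\in\cJ,\ R_i\in\cL).
\]
Here $R_i$ is covered by an arc $e_i\in D_1$ with source $P_{i-1}$ and by an arc $f_i\in D_2$ with source $P_i$. In particular, $P_{i-1},P_i\le R_i$.

Cut the path at the low members $P_i$. Each piece either has a single low $R_i$ between its ends, or is a {\bf high piece}, all of whose inner nodes are high. In a high piece the first arc $e_i$ is low and covers a high member of $\cL$. So there are at most $\Delta$ high pieces. Merge the other pieces into maximal {\bf low runs}, of which there are at most $\Delta+1$.

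Consider a high piece from $P_b$ to $P_c$. We show that every node of $P_b^-$ is joined in $H$ to every node of $P_c^-$ by a walk of length $2$ or $4$. If $c-b\le2$, we walk through the heads of the pairs $R_i$. Otherwise, let $b<i<c-1$. The heads of the high members $P_i$ and $P_{i+1}$ share a node $z_i\in R_{i+1}^+$, so their tails are disjoint. Apply Lemma \ref{lem:low} to their reverses, with the covers $\ov D$ and $D$. It shows that every arc of $D$ or $\ov D$ with source $P_i$ or $P_{i+1}$ has head $z_i$. Hence all the $z_i$ are the same node $z$, which is the head of both $f_{b+1}$ and $e_c$. Thus $z\in R_{b+1}^+\cap R_c^+\subseteq P_b^+\cap P_c^+$, and we walk through $z$.

Consider a low run from $P_b$ to $P_c$. We show that some node of $P_b^-$ is joined in $H$ to some node of $P_c^-$ by a walk of length $0$ or $2$. This is clear if $c-b=1$. Otherwise, for $b<i<c$, the tails of $R_i$ and $R_{i+1}$ share a node $z_i\in P_i^-$, so their heads are disjoint. By Lemma \ref{lem:low}, every arc of $D_1$ or $D_2$ covering either of them has tail $z_i$. Again all the $z_i$ are the same node. It is the tail of both $e_{b+1}$ and $f_c$, so it lies in $P_b^-\cap P_c^-$.

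No two low runs are consecutive, so these walks can be concatenated into an even walk from $Q^-$ to $P^-$ of length at most $4\Delta+2(\Delta+1)$. Its ends are adjacent in $H$, since $P\le\ov Q$. We obtain a closed odd walk, and hence an odd cycle, of length at most $6\Delta+3$.
\end{proof}

Let $x_1$ and $x_2$ be the numbers of extensions made in Cases 1 and 2. In the final state $\nu=\nu_0-2x_1-x_2$. Both the low and the high members form stable sets of $\Gamma$, so exactly one of the source and the target of each arc is low. Thus $|Y|=\lambda=\nu/2$, and
\[
|X|+|Y|=\frac{\nu_0+x_2}2 .
\]
The quantity $\nu-\lambda$ is non-negative at the start, never decreases, and grows by $\Delta$ at each extension made in Case 2. Its final value is $\nu/2\le(\nu_0-x_2)/2$. So the sum of $2\Delta+1$ over these $x_2$ extensions is at most $\nu_0$. Since $\Delta\ge1$, Claim \ref{cl:walk} shows that each term is at least $\max\{3,g/3\}$. Hence $x_2\le\min\{1/3,3/g\}\,\nu_0$, as required.
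\end{proof}

The order $1/g$ of the error cannot be improved. If $H$ is a cycle of odd length $g\ge5$ and $k=n-2$, then $\nu_0=g$ and $\tau=(g+1)/2=(1+1/g)\,\nu_0/2$.

\end{document}
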